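\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sums}{\sideset{}{^*}\sum}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cG}{\mathcal G}
\newcommand{\zero}{\mathbf 0}

\begin{document}

\title{The norm of the quadratic large sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta(X,Y)$ be the squared norm of the matrix of Jacobi symbols $\leg mn$, where $m\le X$ and $n\le Y$ are odd and squarefree. Heath-Brown determined it up to a factor $(XY)^\epsilon$, and Jiang, Lau and Tang have announced its order of magnitude. We prove that
$\Delta(X,X^\theta)\sim\frac4{\pi^2}\lfloor\frac1{1-\theta}\rfloor X$
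whenever $0<\theta<1$ and $1/(1-\theta)$ is not an integer. Thus $\Delta$ is asymptotically an integer multiple of the number of characters, with infinitely many transitions, at $\theta=\frac12,\frac23,\frac34,\dots$. The upper bound extends to a sharp comparison between real characters and their random model, valid for all Dirichlet polynomials. Both results come from an asymptotic formula for the mean square of an arbitrary polynomial, in which the off-diagonal terms are governed by a product of unitary local matrices.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the smallest number $\Delta(X,Y)$ such that
\begin{equation}\label{def}
\sums_{m\le X}\Big|\sums_{n\le Y}a_n\leg mn\Big|^2\le\Delta(X,Y)\sums_{n\le Y}|a_n|^2
\end{equation}
for all complex $a_n$, where a star restricts a sum to odd squarefree positive integers.

When $Y$ is a small power of $X$, the P\'olya--Vinogradov inequality shows that the columns of the matrix $\leg mn$ are almost orthogonal. Then $\Delta(X,Y)$ is asymptotic to the number of rows, which is about $4X/\pi^2$. For general $X$ and $Y$, Heath-Brown \cite[Theorem 1]{HB} proved
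\begin{equation}\label{HB}
\Delta(X,Y)\ll_\epsilon(XY)^\epsilon(X+Y),
\end{equation}
which is a basic tool in the study of quadratic twists of $L$-functions. Jiang, Lau and Tang \cite{JLT} recently removed the factor $(XY)^\epsilon$ when both variables lie in dyadic intervals. They also announced \cite[Remark 1.4]{JLT} that for $2\le Y\le X$,
$$\Delta(X,Y)\asymp X\min\Big\{\sqrt{\log X},\ \frac{\log X}{1+\log(X/Y)}\Big\}.$$

For particular coefficients, off-diagonal terms are known to produce new main terms. Conrey, Farmer and Soundararajan \cite{CFS} found one in the sum of $\leg mn$ over all odd $m\le X$, $n\le Y$. \v Cech \cite{Cech} traced it to a polar line of a double Dirichlet series, on which the residue is essentially a gamma factor times $\zeta(2-2w)$. Terms of the same origin occur in the work of Soundararajan \cite{Sound} and of Conrey and Rodgers \cite{CR}.

We evaluate these terms for arbitrary coefficients. The recursion is Heath-Brown's: a functional equation and duality lead from the lengths $(X,Y)$ to the lengths $(Y,Y^2/X)$. The new point is that this step can be made with no loss at all. On the line $\re(w)=1$, suitably normalized products of $\zeta(2-2w)$ and gamma factors have modulus one, and the remaining arithmetic factors form a tensor product of unitary matrices. Consequently each step raises the normalized value of $\Delta$ by at most $1$, and we construct sequences for which every step raises it by $1$.

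The main result is the following.

\begin{theorem}\label{Main}
Let $0<\theta<1$, and suppose that $1/(1-\theta)$ is not an integer. Then, as $X\to\infty$,
$$\Delta(X,X^\theta)\sim\Delta(X^\theta,X)\sim\frac4{\pi^2}\Big\lfloor\frac1{1-\theta}\Big\rfloor X.$$
\end{theorem}

For the upper bound, the coefficients need not be supported on squarefree integers. Let $\mathbb X$ be the random completely multiplicative function whose values $\mathbb X(p)$ are independent, equal to $0$ with probability $1/(p+1)$, and otherwise equally likely to be $1$ or $-1$.

\begin{theorem}\label{Model}
Let $r\ge1$ be an integer and $0<\theta<r/(r+1)$. Then, uniformly in the complex numbers $a_n$,
$$\sums_{m\le X}\Big|\sum_{\substack{n\le X^\theta\\ n\ \mathrm{odd}}}a_n\leg mn\Big|^2\le(r+o(1))\frac{4X}{\pi^2}\,\mathbb E\Big|\sum_{\substack{n\le X^\theta\\ n\ \mathrm{odd}}}a_n\mathbb X(n)\Big|^2 .$$
If $\theta>(r-1)/r$, the factor $r$ cannot be decreased.
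\end{theorem}

The right-hand side retains all cancellation among the diagonal terms, so the theorem can be applied directly to mollified polynomials and to powers of polynomials.

Both theorems are deduced from the asymptotic formula in Theorem \ref{Formula}. Apart from classical facts, the proofs use only \eqref{HB}. We do not treat the range $Y=X^{1-o(1)}$. At a transition point $\theta=(r-1)/r$ we obtain only, by monotonicity, that the factor lies between $r-1$ and $r$.

\section{Preliminaries and notation}

The letter $p$ denotes an odd prime, and $d,e,f,g,h,k$ denote odd squarefree positive integers. The number $\epsilon>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\epsilon$ and on all fixed parameters and weights. The four characters modulo $8$ are $\psi_j=\leg j\cdot$ for $j=\pm1,\pm2$. We write $\zeta_2$, $L_2$ for Euler products over odd primes, and $\hat W(w)=\int_0^\infty W(x)x^{w-1}dx$.

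Our induction needs a class of functions slightly larger than that of Dirichlet polynomials. For each $p$, put $\lambda=\lambda_p=\sqrt{1+1/p}$ and define functions of $m$ modulo $p^2$ by
\begin{gather*}
u_{00}=1,\quad u_{01}=\sqrt p\,1_{p|m},\quad u_{10}=\leg mp,\quad u_{11}=\sqrt p\,1_{p|m}\leg{m/p}p,\\
v_{00}=1,\quad v_{01}=\lambda^2u_{01}-p^{-1/2},\quad v_{10}=\lambda u_{10},\quad v_{11}=\lambda u_{11}.
\end{gather*}
Let $u_{k,g}$ be the product over all $p$ of $u_{i\gamma}$, where $i=1_{p|k}$ and $\gamma=1_{p|g}$, and define $v_{k,g}$ likewise. The $v_{1,g}$ are variants of Selberg's pseudo-characters (see \cite{Bom}), and similar twists appear in \cite{JLT}. Let $\cP(N)$ be the span of the $u_{k,g}$, or equivalently of the $v_{k,g}$, with $kg^2\le N$. It contains $\leg mn$ for every odd $n\le N$.

Let $\langle F,F'\rangle$ be the mean of $F\overline{F'}$ when the residues of $m$ modulo the various $p^2$ are independent and uniformly distributed on the nonzero classes. The $v_{k,g}$ are orthonormal, and for a Dirichlet polynomial $\|F\|^2$ is the expectation in Theorem \ref{Model}.

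We also use the symbol
$$\sigma(m,k)=\prod_{p|k}\leg{m/p^{\operatorname{ord}_pm}}p\in\{\pm1\},$$
which is completely multiplicative in $m$. Quadratic reciprocity gives
\begin{equation}\label{QR}
\sigma(h,k)=\psi_{-1}(k)^{(h-1)/2}\,\psi_{-1}((h,k))\,\sigma(k,h).
\end{equation}
If $p^2\nmid m$ and $j=1_{p|m}$, then
\begin{equation}\label{xy}
u_{\eta\kappa}(m)=\sigma(m,p)^\eta x^\eta_\kappa(j),\qquad v_{\eta\kappa}(m)=\sigma(m,p)^\eta y^\eta_\kappa(j),
\end{equation}
where
$$x^0_0=y^0_0=1,\quad x^1_0=1-j,\quad x^0_1=x^1_1=\sqrt p\,j,\quad y^0_1=\lambda^2x^0_1-p^{-1/2},\quad y^1_\kappa=\lambda x^1_\kappa.$$
For each $\eta$, the pair $y^\eta_0,y^\eta_1$ is orthonormal for the weights $\pi_j=\lambda^{-2}p^{-j}$ on $\{0,1\}$.

Given matrices $B_p$ with rows and columns indexed by $\{0,1\}^2$, we index $\bigotimes_pB_p$ by pairs of odd squarefree integers in the obvious way. We write $\zero=(0,0)$.

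\begin{lemma}\label{Schur}
Let the $B_p$ have nonnegative entries that are $O(1)$. Suppose that for $p\nmid h$, the entries with exactly one index equal to $\zero$ are $O(p^{-1/2})$, and that $\prod_{p\nmid h}\max(1,B_p(\zero,\zero))\le D$. Then $\bigotimes_pB_p$, restricted to pairs of integers up to $Z$, has norm $\ll D(hZ)^\epsilon$.
\end{lemma}

\begin{proof}
Attach to a pair $(e,g)$ the product $n\le Z^2$ of the primes dividing $eg$ but not $h$. Each $n$ arises $\ll(hZ)^\epsilon$ times, and the entries are $\ll D(hZ)^\epsilon(n,n')/\sqrt{nn'}$. Since $\sum_{n'\le Z^2}(n,n')/n'\ll Z^\epsilon$, Schur's test with weights $n^{-1/2}$ gives the result.
\end{proof}

In particular, if $F=\sum a_{k,g}u_{k,g}\in\cP(N)$, then $\sum|a_{k,g}|^2\ll N^\epsilon\|F\|^2$.

\begin{lemma}\label{Crude}
We have
\begin{equation}\label{crude1}
\sums_{m\le X}\Big|\sum_{k,g\le Z}a_{k,g}u_{k,g}(m)\Big|^2\ll(XZ)^\epsilon\sum_{k,g\le Z}(X+kg)|a_{k,g}|^2 .
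\end{equation}
Hence $\sum^*_{m\le X}|F(m)|^2\ll(XN)^\epsilon(X+N)\|F\|^2$ for $F\in\cP(N)$.
\end{lemma}

\begin{proof}
Apply Cauchy--Schwarz over the divisors $g$ of $m$ and over dyadic ranges of $k$. We have $u_{k,g}(gm')=\pm\sqrt g\leg{m'}k$, with a sign depending only on $k$ and $g$. Now use \eqref{HB} for the sum over $m'\le X/g$.
\end{proof}

\section{Outline of the proof and the functional equation}

Fix an odd class $c$ modulo $8$. We will express the sum of $F\overline{F'}(m)W(m/X)$ over squarefree $m\equiv c\pmod 8$ as a Mellin integral and move the contour to the left. The pole at $w=1$ gives the prediction of the random model. The functional equation turns the rest into a bilinear form in the correlations between the coefficients of $F,F'$ and the functions $v_{h,e}$. This section describes that form.

For each $p$ and $\nu\ge0$, define a linear transform, with values in Laurent polynomials in $z$, by
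$$\big(1_{p^\nu|m}\big)^\vee=\frac{1+z}{(pz)^\nu},\qquad\Big(1_{p^\nu|m}\leg{m/p^\nu}p\Big)^\vee=\frac{z^{-1}-z}{\sqrt p\,(pz)^\nu}.$$
For $\alpha\in\{0,1\}$ put
$$T^\alpha(i\gamma,i'\gamma')=(\sqrt p\,z)^{i+i'}\big((-1_{p^2|m})^\alpha v_{i\gamma}v_{i'\gamma'}\big)^\vee.$$
These matrices are symmetric. Explicitly,
\begin{equation}\label{table}
\begin{aligned}
T^0(00,00)&=1+z,&T^0(10,00)&=\lambda(1-z^2),\\
T^0(01,00)&=p^{-1/2}(\lambda^2z^{-1}-1)(1+z),&T^0(10,01)&=-\lambda p^{-1/2}(1-z^2),\\
T^0(01,01)&=(p^{-1}+(1-p^{-2})z^{-1})(1+z),&T^0(11,00)&=\lambda p^{-1/2}(z^{-1}-z),\\
T^0(10,10)&=\lambda^2(pz^2-z)(1+z),&T^0(11,01)&=\lambda(z^{-1}-z),\\
T^0(11,11)&=\lambda^2(pz-1)(1+z),&T^0(11,10)&=0,
\end{aligned}
\end{equation}
and
\begin{equation}\label{table1}
T^1(i\gamma,i'\gamma')=-(1-i)(1-i')p^{(\gamma+\gamma')/2-2}z^{-2}(1+z).
\end{equation}
For $\eta\in\{0,1\}$, let $T^{\eta,\alpha}_p$ be $\psi_{-1}(p)^{\eta(i+i')}$ times the sum of the terms of $T^\alpha$ whose exponent is congruent to $\eta$ modulo $2$. We always substitute $z=p^{w-1}$.

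\begin{lemma}\label{FE}
The Dirichlet series
$$\mu(d)\sum_{m\equiv c\,(8),\ d^2|m}v_{k,g}(m)v_{k',g'}(m)m^{-w}$$
continues to $\re(w)<0$ as
$$\frac{\zeta_2(3-2w)}4(kk')^{\frac12-w}\sum_h\sum_{\psi\bmod8}\omega_{h,\psi}(w)\psi(kk')\sigma(k,h)\sigma(k',h)\prod_pT_p^{\eta,\alpha}(i\gamma,i'\gamma'),$$
where $\eta,\alpha,i,\gamma,i',\gamma'$ indicate whether $p$ divides $h,d,k,g,k',g'$. Each $\omega=\omega_{h,\psi}$ depends only on $\psi$, $c$ and $h$ modulo $8$, and satisfies
\begin{equation}\label{omega}
|\omega(1+it)|=1\quad(t\in\mathbb R),\qquad\omega(1)=-1.
\end{equation}
It is holomorphic for $\re(w)\le1$, apart from at most a simple pole at $w=1/2$, and has polynomial growth in vertical strips there.
\end{lemma}

\begin{proof}
Let $q=kk'/(k,k')^2$ and $\chi=\leg\cdot q$. Detect the class $c$ by $\frac14\sum_\psi\psi(cm)$. Each series then becomes a finite combination of functions $\psi(n)\sigma(n,q)n^{-w}L_2(w,\psi\chi)$, with $n=\prod p^\nu$. Write
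$$L_2(w,\psi\chi)=\Gamma_\psi\,q^{1/2-w}L_2(1-w,\psi\chi)$$
and take the factor $\zeta_2(2-2w)$ out of the last Euler product. By the definition of the transform, our series equals
$$\frac14\sum_\psi\psi(c)\Gamma_\psi\,\zeta_2(2-2w)(kk')^{\frac12-w}\prod_pT^\alpha(i\gamma,i'\gamma')\Big|_{z=\psi(p)\sigma(p,q)p^{w-1}}.$$
Expand the product, letting $h$ be the product of the primes at which the odd part is chosen. The signs combine to $\psi(h)\sigma(h,k)\sigma(h,k')$, to which we apply \eqref{QR}. It remains to compute $\sum_\psi\psi(ch)\Gamma_\psi$.

For $j=0,1$ put
$$\cG_j(w)=(2\pi)^{w-1}\Gamma(1-w)\big(\sin\tfrac{\pi w}2+(-1)^j\cos\tfrac{\pi w}2\big).$$
The gamma factor in the functional equation of a real primitive character of parity $\pm1$ is $\cG_0\pm\cG_1$. Let $z=2^{w-1}$ and let $\pm$ be the sign of $\psi_{-1}(q)$. For $\psi=\psi_1,\psi_{-1},\psi_2,\psi_{-2}$, the factor $\Gamma_\psi$ is respectively
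$$(\cG_0\pm\cG_1)\frac{1-\psi_2(q)/(2z)}{1-\psi_2(q)z},\qquad\frac{\cG_0\mp\cG_1}{2z^2},\qquad\frac{\cG_0\pm\cG_1}{\sqrt8\,z^3},\qquad\frac{\cG_0\mp\cG_1}{\sqrt8\,z^3}.$$
Thus, with $s_j=(-1)^j\psi_{-1}(ch)$, the quantity $(1-z^2)\sum_\psi\psi(ch)\Gamma_\psi$ equals
$$\sum_{j=0,1}\cG_j\,\psi_{-1}(q)^j\Big\{\psi_2(q)\Big(z-\frac1{2z}\Big)+\frac12+(1-z^2)\Big(\frac{s_j}{2z^2}+\frac{(1+s_j)\psi_2(ch)}{\sqrt8\,z^3}\Big)\Big\}.$$
This is a combination of the four characters evaluated at $q\equiv kk'\pmod8$, and the factor $\psi_{-1}(kk')^{(h-1)/2}$ from \eqref{QR} only permutes them. We obtain the stated formula, with each $\omega$ of the form
$$\omega(w)=\frac{\cG_j(w)\zeta(2-2w)}{\zeta(3-2w)}\cdot\frac{P(z)}{1-z^2/2},$$
where $P(z)$ is one of
$$z-\frac1{2z},\qquad1-\frac1{2z^2},\qquad\frac1{z^2}\Big(\frac12\pm\frac{z^{-1}-z}{\sqrt2}\Big).$$
For $|z|=1$, each choice has $|P(z)|^2=\frac54-\re(z^2)=|1-z^2/2|^2$, and $P(1)=\frac12$. Moreover
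$$|\cG_j(1+it)|^2=\frac\pi t\coth\pi t=|(\cG_0+\cG_1)(1+2it)|^2=\Big|\frac{\zeta(1+2it)}{\zeta(-2it)}\Big|^2.$$
So $|\omega(1+it)|=1$. Finally, as $w\to1$ we have $\cG_j(w)/\zeta(3-2w)\to2$, and $\zeta(0)=-\frac12$.
\end{proof}

We now expand the dependence on $i$ and $i'$ in the two bases from \eqref{xy}. Define $4\times4$ matrices $M_p^{\eta,\alpha}$ and $J_p^\eta$ by
\begin{align}
T_p^{\eta,\alpha}(i\gamma,i'\gamma')&=\sum_{\kappa,\kappa'}M_p^{\eta,\alpha}(\kappa\gamma,\kappa'\gamma')\,x^\eta_\kappa(i)x^\eta_{\kappa'}(i'),\label{M}\\
(T_p^{\eta,0}+T_p^{\eta,1})(i\gamma,i'\gamma')&=\Big(1-\frac{z^2}p\Big)\sum_{\kappa,\kappa'}J_p^\eta(\kappa\gamma,\kappa'\gamma')\,y^\eta_\kappa(i)y^\eta_{\kappa'}(i').\label{J}
\end{align}

\begin{lemma}\label{Unitary}
The matrix $J_p^\eta$ is unitary for $|z|=1$ and is the identity for $z=1$. For $0<|z|\le1$,
\begin{equation}\label{vac}
J_p^0(\zero,\zero)=1+O(|pz|^{-2}),\qquad J_p^1(\zero,\zero)=z\,\frac{1-(pz)^{-2}}{(1+1/p)(1-z^2/p)}.
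\end{equation}
\end{lemma}

\begin{proof}
By \eqref{xy}, the function $1_{p^2\nmid m}v_{i\gamma}v_{i'\gamma'}$ is the sum over $j=0,1$ of $y^i_\gamma(j)y^{i'}_{\gamma'}(j)$ times $1_{p^j\|m}\,\sigma(m,p)^{i+i'}$. The transform of the latter function is $(pz)^{-j}(U^0+U^1)(i,i')$, where
$$U^0=\begin{pmatrix}1-1/p&(z^{-1}-z)/\sqrt p\\(z^{-1}-z)/\sqrt p&1-1/p\end{pmatrix},\qquad U^1=\Big(z-\frac1{pz}\Big)I.$$
Here $U^0$ is the part for which $z^{i+i'}U(i,i')$ is even in $z$. Inverting \eqref{J} by orthonormality gives $(1-z^2/p)J_p^\eta=ODO^t$, where
\begin{align*}
O(\kappa\gamma,ij)&=\psi_{-1}(p)^{\eta i}\sqrt{\pi_i\pi_j}\,y^\eta_\kappa(i)y^i_\gamma(j),\\
D(ij,i'j')&=1_{j=j'}\,z^{i+i'-j}\,U^{\eta+j\bmod2}(i,i').
\end{align*}
The matrix $O$ is real orthogonal. For $|z|=1$, both $U^0$ and $U^1$ are $|1-z^2/p|$ times a unitary matrix, because $z^{-1}-z$ is purely imaginary. For $z=1$ both equal $(1-1/p)I$. This proves the first assertion. The same formula shows that $(1-z^2/p)J_p^\eta(\zero,\zero)$ equals
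$$\Big(1-\frac1p\Big)(\pi_0^2+\pi_1z^2)+2\pi_0\sqrt{\frac{\pi_1}p}\,(1-z^2)+\pi_0\pi_1\Big(1-\frac1{pz^2}\Big)$$
for $\eta=0$, and $\pi_0(z-\frac1{pz})+\pi_1z^{-1}(1-\frac1p)$ for $\eta=1$. This gives \eqref{vac}.
\end{proof}

Put $J_h(w)=\bigotimes_pJ_p^\eta$, with $\eta=1_{p|h}$. By \eqref{vac}, each entry is a product that converges absolutely and uniformly for $3/4\le\re(w)\le1$. On $\re(w)=1$ every finite submatrix has norm at most $1$. Let $\cJ(t)$ be the operator on the space $\ell^2$ with coordinates $(h,\psi,e,g)$ that acts on the block $(h,\psi)$ as $\omega_{h,\psi}(1+it)J_h(1+it)$. Then
\begin{equation}\label{contr}
\|\cJ(t)\|\le1.
\end{equation}

We can now state the asymptotic formula. Fix $0<\theta<1$ and $0<\delta\le1/100$, and put
$$N=X^\theta,\qquad L=X/N,\qquad A=L^\delta,\qquad H(K)=A^{72}K/L.$$
Fix $W_0,\phi\in C_c^\infty(0,\infty)$ with $\phi\ge0$ and $\hat\phi(0)=1$, and define $W\in C_c^\infty(0,\infty)$ by
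\begin{equation}\label{W}
\hat W(w)=\hat W_0(w)\hat\phi(w-1)^2.
\end{equation}
Then $W\ge0$ if $W_0\ge0$, and $W$ tends uniformly to $W_0$ as the support of $\phi$ shrinks to $1$. For $F=\sum b_{k,g}v_{k,g}\in\cP(N)$, let $\Psi_F(K)\in\ell^2$ have the coordinates
\begin{equation}\label{Psi}
\Psi_F(K)_{h,\psi,e,g}=1_{he^2\le H(K)}\sum_k\frac{b_{k,g}}{\sqrt k}\,\psi(k)v_{h,e}(k)\phi\Big(\frac kK\Big),
\end{equation}
and put $\tilde\Psi_F(t)=\int_0^\infty\Psi_F(K)K^{-it}\,dK/K$.

\begin{theorem}\label{Formula}
For $F,F'\in\cP(N)$ of norm at most $1$,
\begin{multline*}
\frac1X\sums_{m\equiv c\,(8)}F(m)\overline{F'(m)}\,W\Big(\frac mX\Big)=\frac{\hat W(1)}{\pi^2}\langle F,F'\rangle\\
+\frac1{8\pi}\int_{\mathbb R}\hat W_0(1+it)X^{it}\big\langle\cJ(t)\tilde\Psi_F(t),\tilde\Psi_{F'}(-t)\big\rangle\,dt+O(X^\epsilon A^{-1/4}).
\end{multline*}
\end{theorem}

The next two sections prove this theorem. We call a quantity negligible if it is $O(X^{-B})$ for every fixed $B$.

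\section{Contribution of the pole at $w=1$}

We first truncate the sieve for squarefree numbers. To remove the pole of $\omega$ at $1/2$, we use the weight $W_1(x)=W(x)-AW(A^2x)$, for which $\hat W_1(w)=(1-A^{1-2w})\hat W(w)$. Put $G=F\overline{F'}$ and
$$S=\sum_{d\le A}\mu(d)\sum_{m\equiv c\,(8),\ d^2|m}G(m)W_1(m/X).$$

\begin{lemma}\label{Sieve}
We have $S=\sum^*_{m\equiv c\,(8)}G(m)W(m/X)+O(X^{1+\epsilon}/A)$.
\end{lemma}

\begin{proof}
Let $Z_p$ be the operator that replaces each factor at $p$ by its value at $0$, and let $\partial_f=\prod_{p|f}(Z_p-1)$. Write $m=m_0\ell^2$ with $m_0$ squarefree. Then $G(m)=\sum_{f|\ell}\partial_fG(m_0)$. By Lemma \ref{Crude}, the terms with $\ell=1$ give the required sum, with an error $\ll X^\epsilon A(X/A^2+N)$. The other terms give
$$\sum_f\ \sums_{m_0\equiv c\,(8)}\partial_fG(m_0)\,w_f\Big(\frac{m_0}X\Big),\qquad w_f(x)=\sum_{\substack{\ell>1\ \mathrm{odd}\\f|\ell}}W_1(\ell^2x)\sum_{\substack{d|\ell\\d\le A}}\mu(d).$$
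Only $\ell>A$ contribute. So $w_f(x)$ vanishes unless $x\ll\max(A,f)^{-2}$, and $w_f(x)\ll X^\epsilon x^{-1/2}/f$.

Furthermore, $w_f(x)$ is negligible for $x\le A^{-5}f^{-2}$. In that range $\ell=1$ may be included in the sum. For $y\le1$, Poisson summation gives
$$\sum_{\ell>0\ \mathrm{odd}}W(\ell^2y)=\tfrac14\hat W(\tfrac12)y^{-1/2}+O(y^B).$$
We apply this with $y=[d,f]^2x$ and $y=A^2[d,f]^2x\le1/A$, and the main terms cancel.

We may therefore assume that $m_0\asymp M$ and $f\asymp D$, with
\begin{equation}\label{ranges}
M\ll X/A^2,\qquad X/A^5\ll MD^2\ll X.
\end{equation}
Write $F=\sum a_{k,g}u_{k,g}$. Then $\partial_fu_{k,g}=0$ unless $f|kg$. If $(k,f)$ and $(g,f)$ are fixed, the factors of $\partial_fu_{k,g}$ at the primes dividing $f$ form a fixed function bounded by $\sqrt{(g,f)}$. The other factors form a function $u_{k_1,g_1}$ with $k_1g_1^2\le N/(f(g,f))$. Hence \eqref{crude1} and the divisor bound give, for $1\le D'\ll X$,
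$$\sum_{f\asymp D'}\ \sums_{m_0\asymp M}|\partial_fF(m_0)|^2\ll X^\epsilon(MD'+N/D').$$
Since $Z_p$ respects products,
$$\partial_fG=\sum_{f=f_0f_1f_2}\partial_{f_0f_1}F\cdot\overline{\partial_{f_0f_2}F'}.$$
By Cauchy--Schwarz, the range $f_i\asymp D_i$ contributes to $\sum_f\sum^*_{m_0}|\partial_fG(m_0)|$ an amount
$$\ll X^\epsilon\Big(MD_0D_1^2+\frac N{D_0}\Big)^{\frac12}\Big(MD_0D_2^2+\frac N{D_0}\Big)^{\frac12}\ll X^\epsilon\big(MD+\sqrt{XN}\big).$$
We multiply by $X^\epsilon(X/M)^{1/2}/D$ and use \eqref{ranges}. The result is $\ll X^\epsilon(X/A+A^3\sqrt{XN})\ll X^{1+\epsilon}/A$.
\end{proof}

Now apply Mellin inversion to $S$ and move the contour to $\re(w)=-1$. The coefficients are periodic, so the only pole is at $w=1$. If $\mathbb M$ denotes the mean over all integers, its residue is
$$\frac{X\hat W_1(1)}8\sum_{d\le A}\mu(d)\,\mathbb M(1_{d^2|m}G).$$
The sum over all $d$ would be $\prod_p(1-p^{-2})\langle F,F'\rangle=8\pi^{-2}\langle F,F'\rangle$. To bound the tail, let $E_p$ be the matrix with entries
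$$\mathbb M(1_{p^2|m}v_{i\gamma}v_{i'\gamma'})=(1-i)(1-i')p^{(\gamma+\gamma')/2-2}.$$
The matrix $\mathbb M(v_{i\gamma}v_{i'\gamma'})$ is $(1-p^{-2})I+E_p$. So the form given by the terms $d>A$ is bounded entrywise by $A^{-1/2}\bigotimes_p(I+2\sqrt pE_p)$. By Lemma \ref{Schur},
\begin{equation}\label{pole}
\frac SX=\frac{\hat W(1)}{\pi^2}\langle F,F'\rangle+\mathcal T+O(X^\epsilon A^{-1/2}),
\end{equation}
where $X\mathcal T$ is the integral over $\re(w)=-1$.

\section{Contribution of the dual sum}

A \emph{local term} at $p$ is a monomial $Cz^\nu$ occurring in an entry $(\kappa\gamma,\kappa'\gamma')$ of some $M_p^{\eta,\alpha}$, taken together with these indices. The \emph{trivial} term is $M_p^{0,0}(\zero,\zero)=1$. A term with $\alpha=1$ is a \emph{sieve term}. A term with $\alpha=0$ is \emph{regular} in the following three cases, and \emph{irregular} otherwise:
\begin{itemize}
\item $\gamma=\gamma'$ and $\kappa=\kappa'=0$;
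\item $\gamma=\gamma'$, $\kappa=\kappa'=1$ and $\nu\ge2-\gamma$;
\item $\gamma=\gamma'=0$, $\kappa\ne\kappa'$ and $\nu=2$.
\end{itemize}
Put $\beta=1/2$ if $\eta=0$ and exactly one of the two indices is $\zero$, and $\beta=0$ otherwise. Put also
$$s=\kappa+\gamma(1-\gamma'),\qquad s'=\kappa'+\gamma'(1-\gamma).$$

\begin{lemma}\label{Terms}
The following statements hold, as do those with primed and unprimed letters exchanged.
\begin{enumerate}
\item For a regular term, $C\ll p^{-\beta}$ and $\eta+2\kappa\le\nu+2\gamma'$.
\item For an irregular term, $s+s'\ge1$, $C\ll p^{-\beta-(s+s')/2}$, and
$$\eta+2\kappa\le\nu+4,\qquad\kappa+\eta(1-\gamma)\le\nu+2\gamma'+s.$$
\item For a sieve term, $C\ll p^{(\gamma+\gamma')/2-2}\le p^{-\beta-1}$ and $\eta+2\kappa\le\nu+4$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{M}, the entry $(\kappa\gamma,\kappa'\gamma')$ is $p^{-(\kappa+\kappa')/2}$ times a signed sum of entries $T_p^{\eta,\alpha}(i\gamma,i'\gamma')$ with $i\le\kappa$ and $i'\le\kappa'$. So (3) follows from \eqref{table1}, where $\nu=\eta-2$.

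In \eqref{table}, every exponent is at least $-\max(\gamma,\gamma')$. Since $\nu\equiv\eta\pmod2$, this gives $\nu\ge\eta-2\eta\max(\gamma,\gamma')$. Together with the definition of a regular term, it implies the inequalities for the exponents in (1) and (2).

All coefficients in \eqref{table} are $O(p^{-|\gamma-\gamma'|/2})$, except those with $i=i'=1$, $\gamma=\gamma'$ and $\nu\ge2-\gamma$, which are $O(p)$. As $s+s'=\kappa+\kappa'+|\gamma-\gamma'|$, the bounds for $C$ follow when $\beta=0$. When $\beta=1/2$ they follow from
\begin{gather*}
M_p^{0,0}(10,00)=p^{-1/2}(\lambda-1-\lambda z^2),\\
M_p^{0,0}(01,00)=p^{-3/2},\qquad M_p^{0,0}(11,00)=-p^{-2}.\qedhere
\end{gather*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{Formula}]
Let $\mathfrak m$ be a choice of a local term at every prime, trivial at all but finitely many. Its indices $\eta,\alpha,\kappa,\gamma,\kappa',\gamma'$ define integers $h,d,e,g,e',g'$. Let $n$ be the product of the primes with an irregular term, and put
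$$C_{\mathfrak m}=\prod_pC,\qquad Q=\prod_pp^\nu,\qquad E=\prod_{p|n}p^s,\qquad E'=\prod_{p|n}p^{s'}.$$
Lemma \ref{Terms} gives $EE'\ge n$ and
\begin{equation}\label{sizes}
he^2\le Qg'^2(dn)^4,\qquad\frac{he}{(h,g)}\le Qg'^2d^4E,
\end{equation}
as well as the symmetric inequalities. Define
$$\Phi_{h,\psi,e,g}(K)=\sum_k\frac{b_{k,g}}{\sqrt k}\,\psi(k)u_{h,e}(k)\phi\Big(\frac kK\Big),$$
and define $\Phi'$ in the same way from $F'$. By Lemma \ref{FE}, \eqref{xy}, \eqref{M} and \eqref{W},
\begin{equation}\label{dual}
\mathcal T=\frac14\sum_\psi\iint\sum_{\mathfrak m:\ d\le A}C_{\mathfrak m}V_{h,\psi}\Big(\frac{XQ}{KK'}\Big)\Phi_{h,\psi,e,g}(K)\overline{\Phi'_{h,\psi,e',g'}(K')}\,\frac{dK\,dK'}{KK'},
\end{equation}
where
$$V_{h,\psi}(x)=\frac1{2\pi i}\int\hat W_0(w)(1-A^{1-2w})\,\omega_{h,\psi}(w)\zeta_2(3-2w)\,x^{w-1}dw.$$
The last integral may be taken on any line $\re(w)<1$. Hence $V_{h,\psi}(x)\ll(A^2/x)^B$ for every $B>0$. In particular $V_{h,\psi}\ll X^\epsilon$ in \eqref{dual}, since $Q\ge(dgg')^{-2}$ and $1\ll K,K'\ll N$.

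The contributing terms have $d,e,g,e',g'\le X$. They satisfy $\sum|C_{\mathfrak m}|Q^{-2}\ll X^{O(1)}$, because at a prime not dividing these integers the only nontrivial term is $z$. So, with a negligible error, we may impose the condition
\begin{equation}\label{cut}
XQ\le A^3KK'.
\end{equation}
Since $K'g'^2\ll N$ whenever $\Phi'\ne0$, this implies
\begin{equation}\label{Qsize}
Qg'^2\ll A^3K/L,
\end{equation}
and symmetrically. In particular $h\le X^{O(1)}$, by \eqref{sizes} and $n\le ee'gg'$.

\smallskip
\emph{The terms with $n>A^{16}$.} Put $\varrho=1+he/((h,g)K)$, and define $\varrho'$ symmetrically. For each $K$ and $\psi$,
\begin{equation}\label{mass}
\sum_{h,e,g\le X^{O(1)}}\varrho^{-1}|\Phi_{h,\psi,e,g}(K)|^2\ll X^\epsilon.
\end{equation}
To see this, fix $g$ and then the divisors $h_2=(h,g)$ and $(e,h_2)$ of $g$, for which there are $O(X^\epsilon)$ choices. Then $u_{h,e}(k)$ is $u_{h/h_2,e}(k)$ times a fixed function of $k$ bounded by $1$. The dual of \eqref{crude1} bounds this part of the sum by $X^\epsilon\sum_k|b_{k,g}|^2$, and \eqref{mass} follows.

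By \eqref{sizes} and \eqref{Qsize}, for $n>A^{16}$ we have
$$\varrho\varrho'\ll A^{14}\Big(1+\frac EL\Big)\Big(1+\frac{E'}L\Big)\le A^{14}EE'\Big(\frac1n+\frac3L\Big)\ll\frac{EE'}{A^2}.$$
For fixed $h$, the sums of $|C_{\mathfrak m}|\sqrt{EE'}$ over all $\mathfrak m$ with given $(e,g)$ and $(e',g')$ form a tensor product. By Lemma \ref{Terms}, it satisfies the hypotheses of Lemma \ref{Schur} with $D\ll1$. We apply that lemma, then Cauchy--Schwarz in $h$, and then \eqref{mass}. The terms with $n>A^{16}$ thus contribute $O(X^\epsilon/A)$.

\smallskip
\emph{The terms with $n\le A^{16}$.} Here \eqref{sizes} and \eqref{Qsize} give $he^2\ll A^{71}K/L$. So for large $X$ we have $he^2\le H(K)$, and likewise $he'^2\le H(K')$. Now $x^\eta_\kappa=\sum_{\kappa'}R^\eta(\kappa,\kappa')y^\eta_{\kappa'}$, with
$$R^0=\begin{pmatrix}1&0\\\lambda^{-2}p^{-1/2}&\lambda^{-2}\end{pmatrix},\qquad R^1=\lambda^{-1}I.$$
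Let $R_h$ be the corresponding tensor product. For the terms under consideration,
$$\Phi_{h,\psi,e,g}(K)=\sum_{f|e}R_h(e,f)\,\Psi_F(K)_{h,\psi,f,g},$$
and similarly for $\Phi'$. We substitute these expressions in \eqref{dual}. They make sense for every $e$, are $\ll X^{O(1)}$, and vanish unless $h,g\le X$.

After this substitution we can remove the condition \eqref{cut} with a negligible error. Indeed, at a prime not dividing $dnhgg'$ every nontrivial term has $\nu\ge2$, so again $\sum|C_{\mathfrak m}|Q^{-2}\ll X^{O(1)}$.

Next we write $V_{h,\psi}$ as an integral over $\re(w)=1-1/\log X$, and remove the conditions $d\le A$ and $n\le A^{16}$. Every added term has $dn>A$. So for each $h$ and $w$, the added terms form a matrix in $(f,g)$, $(f',g')$ that is bounded entrywise by
$$A^{-1/4}\bigotimes_p(R^\eta)^tB_pR^\eta.$$
Here $R^\eta$ acts on the index $\kappa$, and $B_p$ is the sum of $|Cz^\nu|$ over the local terms, with irregular and sieve terms multiplied by $p^{1/4}$. A regular term has $\nu<0$ only if $p|h$, and then $|z^\nu|\ll1$. For all other terms $|z^\nu|\le p^{1/4}$. Lemma \ref{Terms} therefore shows that Lemma \ref{Schur} applies. For $p\nmid h$, the $(\zero,\zero)$ entry is $1+O(|z|^2/p+p^{-3/2})$, so we may take $D=(\log X)^{O(1)}$. Also $\|\Psi_F(K)\|\ll X^\epsilon$, by Lemma \ref{Crude} and duality. Hence the added terms contribute $O(X^\epsilon A^{-1/4})$.

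The completed sum over $\mathfrak m$ converges absolutely. By \eqref{M} and \eqref{J} it equals
$$\bigotimes_p(R^\eta)^t(M_p^{\eta,0}+M_p^{\eta,1})R^\eta=\frac{J_h(w)}{\zeta_2(3-2w)}.$$
Only finitely many entries occur, so we may move the contour to $\re(w)=1$. There the term $A^{1-2w}$ contributes $O(X^\epsilon/A)$, by \eqref{contr}. Integrating over $K$ and $K'$ gives the integral in the theorem. Together with Lemma \ref{Sieve} and \eqref{pole}, this completes the proof.
\end{proof}

\section{The upper bound and removal of the weights}

\begin{theorem}\label{Upper}
Let $r\ge1$ be an integer and $0<\theta<r/(r+1)$. Let $W\ge0$ be continuous with compact support in $(0,\infty)$. Then, uniformly for $F\in\cP(X^\theta)$,
$$\sums_{m\equiv c\,(8)}|F(m)|^2W(m/X)\le(r+o(1))\frac{X\hat W(1)}{\pi^2}\|F\|^2.$$
\end{theorem}

\begin{proof}
We may majorize $W$ by a weight of the form \eqref{W}, with $W_0\ge0$ and an integral arbitrarily close to that of $W$. So it suffices to treat such weights. Take $\|F\|=1$. By Theorem \ref{Formula}, \eqref{contr} and Plancherel's theorem,
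\begin{equation}\label{step}
\frac1X\sums_{m\equiv c\,(8)}|F(m)|^2W\Big(\frac mX\Big)\le\hat W(1)\Big(\frac1{\pi^2}+\frac14\int\|\Psi_F(K)\|^2\frac{dK}K\Big)+o(1).
\end{equation}
Since $(1-\theta)/\theta>1/r$, we can choose $\delta$ so small that
$$H(K)\le K^{\theta'}\quad\text{for all }1\ll K\ll N,$$
with a fixed $\theta'<(r-1)/r$. Moreover $\Psi_F(K)=0$ unless $K\ge L/A^{72}$, which tends to infinity. If $r=1$, it follows that $\Psi_F=0$, and we are done.

Let $r\ge2$ and assume the theorem for $r-1$. Apply it in each class modulo $8$ with the weight $\phi(x)/x$. For any $G_\psi\in\cP(H(K))$ we get
$$\sums_k\frac{\phi(k/K)}k\Big|\sum_\psi\psi(k)G_\psi(k)\Big|^2\le(r-1+o(1))\frac4{\pi^2}\sum_\psi\|G_\psi\|^2.$$
The $v_{h,e}$ are orthonormal. So the dual inequality, used for each $g$, gives
$$\|\Psi_F(K)\|^2\le(r-1+o(1))\frac4{\pi^2}\sum_{k,g}|b_{k,g}|^2\phi(k/K).$$
Therefore
\begin{equation}\label{Bessel}
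\int\|\Psi_F(K)\|^2\frac{dK}K\le(r-1+o(1))\frac4{\pi^2},
\end{equation}
and \eqref{step} completes the induction.
\end{proof}

To pass to a sharp cutoff, fix $\delta_1>0$ with $\theta/(1-\delta_1)<r/(r+1)$. The integers $m\le X^{1-\delta_1}$ contribute $o(X)\|F\|^2$, by Lemma \ref{Crude}. We cover the others by the intervals $(2^{-j-1}X,2^{-j}X]$ and apply Theorem \ref{Upper} to each. This yields
$$\sums_{m\le X,\ m\equiv c\,(8)}|F(m)|^2\le(r+o(1))\frac X{\pi^2}\|F\|^2.$$
Summing over $c$ proves the inequality in Theorem \ref{Model}.

For coefficients supported on squarefree integers we have $\|F\|^2\le\sum|a_n|^2$, so the upper bound for $\Delta(X,X^\theta)$ follows. By duality, $\Delta(X^\theta,X)$ is the best constant in \eqref{def}, for $Y=X^\theta$, with $\leg nm$ in place of $\leg mn$. This change only multiplies $a_n$ by $\psi_{-1}(n)$ when $c\equiv3\pmod4$, so the same bound holds.

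\section{Proving that the bound is attained}

The case $r=1$ follows by taking $a_n=1_{n=1}$. Let $r\ge2$ and $(r-1)/r<\theta<1$.

The idea is to sum a product of Jacobi symbols along a chain $1,k_1,\dots,k_{r-1},m$. The functional equation in $k_j$ exchanges the two ratios next to $k_j$. If all $r$ ratios exceed $X^{1-\theta}$, any of them can be moved to the last place. The same function of $m$ then has $r$ different expansions of length at most $X^\theta$, and we add them. We verify this through Theorem \ref{Formula}.

Since $1/r>1-\theta$, we can fix a real antisymmetric function $\Omega\in C_c^\infty((1-\theta,1)^r)$ that does not vanish identically on the hyperplane where the coordinates sum to $1$. Fix $P\ge3$, and put
$$\Lambda=\log X,\qquad\ell(K)=\frac{\log K}\Lambda,\qquad\rho(m)=\prod_{p\le P}\lambda_p1_{p\nmid m}.$$
Then $\|\rho\|=1$. For $1\le j\le r$ and $\boldsymbol\tau=(\tau_j,\dots,\tau_r)$, define
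$$F_j(m;\boldsymbol\tau)=\sum_kb_j(k;\boldsymbol\tau)v_{k,1}(m)$$
recursively by
\begin{align*}
b_1(k;\tau_1,\dots,\tau_r)&=1_{k=1}\,\Omega(\tau_1,\tau_2-\tau_1,\dots,\tau_r-\tau_{r-1}),\\
b_j(k;\boldsymbol\tau)&=\frac{\rho(k)}{\sqrt{k\Lambda}}\,F_{j-1}(k;\ell(k),\boldsymbol\tau)\qquad(j\ge2).
\end{align*}
Thus $b_j(k;\boldsymbol\tau)$ is a combination of values $\Omega(\dots,\tau_j-\ell(k),\tau_{j+1}-\tau_j,\dots)$, in which the coefficients and the first $j-1$ arguments do not depend on $\boldsymbol\tau$. It vanishes unless $1-\theta<\tau_j<r$, $k\le X^{\tau_j+\theta-1}$, and $k$ has no prime factor up to $P$. The antisymmetry of $\Omega$ gives, for $j\ge2$,
\begin{equation}\label{anti}
b_{j-1}(h;\tau_j+\ell(h)-\tau,\boldsymbol\tau)=-b_{j-1}(h;\tau,\boldsymbol\tau).
\end{equation}

We have, uniformly in the parameters,
\begin{gather}
\|F_j\|+\|\partial F_j/\partial\tau_j\|\ll1,\label{bdd}\\
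\sums_{k\asymp K}\frac1k\big|F_j(k;\ell(k),\dots)-F_j(k;\ell(K),\dots)\big|^2\ll\Lambda^{-2}.\label{freeze}
\end{gather}
We prove these by induction for all $\Omega\in C_c^\infty((1-\theta,1)^r)$, antisymmetric or not. Differentiating only changes $\Omega$, and \eqref{bdd} is clear for $j=1$. The difference in \eqref{freeze} is an integral of $\partial F_j/\partial\tau_j$ over an interval of length $O(1/\Lambda)$ around $\ell(K)$. So \eqref{freeze} follows from \eqref{bdd}, Cauchy--Schwarz and Theorem \ref{Upper}. Summing over $O(\Lambda)$ dyadic ranges of $k$, with Theorem \ref{Upper} again, gives \eqref{bdd} for $j+1$.

The next lemma says that $F_j$ is an approximate eigenvector with eigenvalue $j$.

\begin{lemma}\label{Eigen}
Let $1\le j\le r$, let $G\in\{1,\rho\}$, and let $\chi$ be a character modulo $8$. Put
$$F=G\sum_k\chi(k)b_j(k;\boldsymbol\tau)v_{k,1},\qquad X_j=X^{\tau_j}.$$
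Fix $\theta_1<1$ and a continuous $W$ with compact support in $(0,\infty)$. Then
$$\frac1{X_j}\sums_{m\equiv c\,(8)}F(m)\overline{F'(m)}\,W\Big(\frac m{X_j}\Big)=j\,\frac{\hat W(1)}{\pi^2}\langle F,F'\rangle+o(1),$$
uniformly in $\boldsymbol\tau$ and in $F'\in\cP(X_j^{\theta_1})$ with $\|F'\|\le1$.
\end{lemma}

\begin{proof}
By Theorem \ref{Upper} and uniform approximation, we may assume that $W$ has the form \eqref{W}. We may also assume that $r(1-\theta_1)<(1-\theta)/2$. Apply Theorem \ref{Formula} with $X_j,\theta_1$ in place of $X,\theta$, and with $\delta=1/100$. Then $H(K)\ge KX^{(\theta-1)/2}$. By \eqref{Bessel}, $\Psi_{F'}$ is bounded in $L^2(dK/K)$.

If $j=1$, only $k=1$ occurs in \eqref{Psi}. Then $K\asymp1$ and $H(K)<1$, so $\Psi_F=0$ and the lemma follows.

Let $j\ge2$ and assume the lemma for $j-1$. Write $\rho=\sum\rho_ev_{1,e}$ and $G=\sum G_gv_{1,g}$, and define
$$\Xi(K)_{h,\psi,e,g}=\Lambda^{-1/2}\,1_{\psi=\chi}\,b_{j-1}(h;\ell(K),\boldsymbol\tau)\,\rho_eG_g.$$
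This vector is supported on $he^2\le H(K)$. In \eqref{Psi}, replace $\ell(k)$ by $\ell(K)$ using \eqref{freeze}. Then apply the induction hypothesis to $\rho F_{j-1}$, in each class modulo $8$, with the weight $\phi(x)/x$ and an arbitrary unit vector of $\cP(H(K))$. This gives
$$\Big\|\Psi_F(K)-\frac{4(j-1)}{\pi^2}\,\Xi(K)\Big\|=o(\Lambda^{-1/2}).$$
The variable $\log K$ runs over an interval of length $O(\Lambda)$, so the difference is $o(1)$ in $L^2(dK/K)$.

Define $\tilde\Xi$ in the same way as $\tilde\Psi_F$. By \eqref{bdd}, we have $\int t^2\|\tilde\Xi(t)\|^2dt\ll\Lambda^{-2}$. Hence the range $|t|>\Lambda^{-1/2}$ carries only $o(1)$ of the $L^2$ norm of $\tilde\Xi$.

Let $|t|\le\Lambda^{-1/2}$, let $\xi$ be the unit vector $(\rho_eG_g)_{e,g}$, and let $h\le X^r$ have no prime factor up to $P$. At the primes $p\le P$ we have $J_p^0=I+o(1)$, by Lemma \ref{Unitary}. By the same lemma and \eqref{vac}, the entries $J_p^0(\zero,\zero)$ at the other primes $p\nmid h$ have product $1+o(1)$. At the primes $p|h$ we have $J_p^1(\zero,\zero)=p^{it}(1+O(|t|\log p/p))$, and $\sum_{p|h}\log p/p\ll\log\Lambda$. Thus
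$$\langle J_h(1+it)\xi,\xi\rangle=h^{it}+o(1).$$
Since $J_h(1+it)$ is a contraction, it follows that $J_h(1+it)\xi=h^{it}\xi+o(1)$ in norm. By \eqref{omega}, the operator $X_j^{it}\cJ(t)$ therefore multiplies the block $h$ of $\tilde\Xi(t)$ by $-(X_jh)^{it}$, up to a relative error $o(1)$. On the other hand, \eqref{anti} says precisely that
$$-(X_jh)^{it}\,\tilde\Xi(t)_{h,\psi,e,g}=\tilde\Xi(-t)_{h,\psi,e,g}.$$
By Plancherel's theorem, the second main term in Theorem \ref{Formula} is consequently
$$(j-1)\frac{\hat W(1)}{\pi^2}\int\langle\Xi(K),\Psi_{F'}(K)\rangle\frac{dK}K+o(1).$$
If $F'=\sum b'_{k,g}v_{k,g}$, the last integral equals
$$\sum_{k,g}G_g\,\overline{b'_{k,g}}\,\frac{\chi(k)\rho(k)}{\sqrt{k\Lambda}}\int F_{j-1}(k;\ell(K),\boldsymbol\tau)\phi\Big(\frac kK\Big)\frac{dK}K=\langle F,F'\rangle+o(1),$$
by \eqref{freeze}. Adding the first main term completes the induction.
\end{proof}

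\begin{proof}[Completion of the proofs of Theorems \ref{Main} and \ref{Model}]
By \eqref{freeze} and Lemma \ref{Eigen}, for $j\ge2$,
\begin{equation}\label{norms}
\begin{aligned}
\|F_j(\cdot;\boldsymbol\tau)\|^2&=\frac1\Lambda\int\sums_k\frac{\phi(k/K)}k\big|\rho(k)F_{j-1}(k;\ell(K),\boldsymbol\tau)\big|^2\frac{dK}K+o(1)\\
&=\frac{4(j-1)}{\pi^2}\int\|F_{j-1}(\cdot;\tau,\boldsymbol\tau)\|^2d\tau+o(1).
\end{aligned}
\end{equation}
Put $F=F_r(\cdot;1)$. By iteration and the choice of $\Omega$, the norm $\|F\|$ tends to a positive limit independent of $P$. We have
$$F(m)=\sums_{n\le X^\theta}a_n\leg mn,\qquad a_n=b_r(n;1)\prod_{p|n}\lambda_p.$$
Apply Lemma \ref{Eigen} with $F'$ proportional to $F$ and with $W$ increasing to $1_{(0,1)}$, and sum over $c$. This gives
\begin{equation}\label{lower}
\sums_{m\le X}|F(m)|^2\ge(r-o(1))\frac{4X}{\pi^2}\|F\|^2,
\end{equation}
which proves the last assertion of Theorem \ref{Model}. Taking $\chi=\psi_{-1}$ in the classes $c\equiv3\pmod4$ gives the same inequality with $\leg nm$ in place of $\leg mn$.

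It remains to compare $\|F\|^2$ with
$$\sum_n|a_n|^2=\sum_n|b_r(n;1)|^2\sum_{d|n}\frac1d.$$
Since $\sum_{d|n}1/d\ll\log\Lambda$, the estimate \eqref{freeze} shows that this is given by the first line of \eqref{norms}, for $j=r$, with the factor $\sum_{d|k}1/d$ inserted. The term $d=1$ gives $\|F\|^2+o(1)$. The terms $d>X^{(1-\theta)/4}$ give $o(1)$, by the divisor bound.

Every other contributing $d$ is composed of primes larger than $P$. For such $d$, the function $1_{d|m}\,\rho F_{r-1}$ lies in $\cP(O(KX^{(\theta-1)/2}))$, and its squared norm is at most $\|F_{r-1}\|^2/d$. By Theorem \ref{Upper} and \eqref{norms}, these terms contribute $\ll\sum_{d>P}d^{-2}\|F\|^2$ once $X$ is large, with a constant independent of $P$. Hence
$$\sum_n|a_n|^2\le\big(1+O(1/P)+o(1)\big)\|F\|^2.$$
We combine this with \eqref{lower}, and let first $X$ and then $P$ tend to infinity. Both $\Delta(X,X^\theta)$ and $\Delta(X^\theta,X)$ are therefore at least $(r-o(1))4X/\pi^2$.

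Finally, if $1/(1-\theta)$ is not an integer, then $r=\lfloor1/(1-\theta)\rfloor$ satisfies $(r-1)/r<\theta<r/(r+1)$. So the upper and lower bounds agree.
\end{proof}

\end{document}
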